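\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\La}{\Lambda}
\newcommand{\dd}{\partial}
\newcommand{\Sop}{\Sigma_{\mathrm{op}}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
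\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Brane}{Brane}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Exact Fillings and Legendrian Weaves]{Exact Fillings and Legendrian Weaves\\ \vspace{0.3cm}{\footnotesize -- Existence and uniqueness over marked surfaces --}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
First, we determine which exact Lagrangian fillings of a Legendrian positive braid closure, over any marked surface, are Hamiltonian isotopic to Legendrian weaves. They are exactly the fillings that can be oriented compatibly with the braid. Nothing is assumed about the Maslov class, and if the braid contains a half twist then every exact filling is a weave. This gives a necessary and sufficient condition for the conjugate Lagrangian of an arbitrary plabic graph, reduced or not, to be a weave.

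Second, we show that the weave is unique: two free weaves give Hamiltonian isotopic fillings if and only if they are connected through embedded fillings by a finite list of local moves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The aim of this article is to decide which Lagrangian fillings are Legendrian weaves, and when two weaves define the same filling. R.~Casals and W.~Li proved that the conjugate Lagrangians of three families of plabic graphs are Hamiltonian isotopic to weaves \cite[Theorem 1.1]{CL}. We replace these families by a necessary and sufficient condition. It involves only the boundary and the orientation of the surface, and it also applies to fillings with no combinatorial origin.

\subsection{Scientific context}
Conjugate Lagrangians were constructed in \cite{STWZ} and Legendrian weaves in \cite{CZ}; see \cite{Cas} for a recent account of their role in cluster theory. The graphs treated in \cite{CL} are those of ideal $n$-triangulations, grid plabic fences, and reduced plabic graphs for $\mathrm{Gr}(2,m)$. In their discussion of torus links, Casals and Li conjectured that every conjugate filling is a weave \cite[Section 4.5]{CL}. Casals, Le, Sherman-Bennett and Weng proved this for reduced plabic graphs in the disk \cite[Theorem A]{CLSW}, which is the closest earlier result. Both arguments are diagrammatic and need a presentation of the filling to start from. Likewise, the study of spectral networks in \cite{CN} concerns fillings that are already branched covers of the base.

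Results on arbitrary fillings go back to Eliashberg and Polterovich, who proved that the Lagrangian disk filling the unknot is unique \cite{EP}. C\^ot\'e and Dimitroglou Rizell extended their work to cotangent fibers over open surfaces \cite{CD}. As for equivalences, Casals and Zaslow gave local moves that preserve a weave up to isotopy \cite[Theorem 4.2]{CZ}. We prove a converse for free weaves.

\subsection{Main results}
Let $\Sigma$ be a closed connected oriented surface, $P\subset\Sigma$ a finite non-empty set of marked points, and $\Sop=\Sigma\setminus P$. A positive braid closure $\La\subset T^{*,\infty}\Sop$ consists of an $n$-stranded positive braid around each marked point. An orientation of a filling of $\La$ is \emph{coherent} if it induces the braid orientation on every strand. Precise definitions are in Section \ref{sec:prelim}.

\medskip
\textbf{First}, we characterize the fillings that are weaves.

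\begin{thm}\label{thm:exist}
Let $L\subset T^*\Sop$ be an embedded exact Lagrangian filling of a positive braid closure $\La$.
\begin{enumerate}
\item There is a compactly supported Hamiltonian isotopy from $L$ to the Lagrangian projection of a free weave if and only if $L$ has a coherent orientation.
\item If the braid at some marked point contains a half twist, then $L$ has a coherent orientation.
\end{enumerate}
\end{thm}

For $\Sop=\R^2$ and the braid $\beta\Delta^2$, this says that every exact filling in the $4$-ball of the rainbow closure of a positive braid $\beta$ is a weave. The filling is not even assumed to be orientable. In general the orientation condition cannot be dropped (Example \ref{ex:bigon}).

For a plabic graph $\bG\subset\Sop$, let $\La(\bG)$ be its alternating Legendrian and $L(\bG)$ its conjugate filling \cite[Section 2.1]{CL}. As in \cite{CL}, the Hamiltonian isotopies in the next statement may move the Legendrian boundary.

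\begin{cor}\label{cor:plabic}
Let $\bG\subset\Sop$ be any plabic graph. Then $L(\bG)$ is Hamiltonian isotopic to the Lagrangian projection of a free weave if and only if $\La(\bG)$ is Legendrian isotopic to a positive braid closure in such a way that some orientation of $L(\bG)$ becomes coherent. The condition on orientations is automatic if $\La(\bG)$ is a knot, if the closure contains a half twist, or if the isotopy is through immersed fronts.
\end{cor}

This proves the conjecture of \cite[Section 4.5]{CL} for all the links $\La_{\beta\Delta^2}$ considered there. It also applies to minimal graphs with peripheral strands in every genus, without reference to a triangulation (Proposition \ref{prop:webs}).

\medskip
\textbf{Second}, the weave is unique up to the local moves (M1)--(M4) of Section \ref{ssec:weaves}.

\begin{thm}\label{thm:unique}
Two free weaves with boundary $\La$ have compactly supported Hamiltonian isotopic Lagrangian projections if and only if they are joined by a path of embedded exact fillings which are free weaves except at finitely many times, when one of the moves \textup{(M1)--(M4)} takes place.
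\end{thm}

In particular, once the isotopy of the boundary is fixed, the weave of Corollary \ref{cor:plabic} agrees up to moves with the explicit weaves of \cite{CL,CLSW} whenever those are defined. No move is possible with two sheets, and this yields a converse to \cite[Theorem 1.1]{CL} in rank two.

\begin{cor}\label{cor:two}
Suppose that $\chi(\Sop)<0$ and that $\La$ is the trivial $2$-braid at each marked point. The Hamiltonian isotopy classes of coherently orientable exact fillings of $\La$ are in bijection with the isotopy classes of ideal triangulations of $(\Sigma,P)$. Each class contains a conjugate Lagrangian.
\end{cor}

The proofs move the cotangent fibration instead of the filling. If the Maslov class vanishes, $L$ is holomorphic for an almost complex structure all of whose curves are Lagrangian. Such structures are classical in the geometry of Monge--Amp\`ere equations \cite{LRC,Don}. Following Gromov \cite{Gro}, we then foliate the cotangent bundle by holomorphic planes, and $L$ is a branched cover of the leaf space. No taming symplectic form is available to bound the area of the leaves. The main analytic step is an estimate that replaces it (Lemma \ref{lem:area}). Sections \ref{sec:fibration} and \ref{sec:graded} contain this geometric part. Section \ref{sec:sheaves} uses the sheaf quantization of Jin and Treumann \cite{JT} to prove that the Maslov class does vanish, in the spirit of the results of Kragh and Guillermou for closed Lagrangians \cite{Kra,Gui}. Section \ref{sec:appl} proves the corollaries.

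Two questions are left open. We give no test on an arbitrary graph $\bG$ that decides whether $\La(\bG)$ is a positive braid closure. Also, a weave in Theorem \ref{thm:unique} is a Legendrian surface, and for $n\geq3$ we do not prove that its $n$-graph alone determines the filling.

\section{Lagrangian fillings and weaves}\label{sec:prelim}

We write $\lambda$ for the Liouville form, $\omega=d\lambda$, and $\pi$ for the cotangent projection.

\subsection{Fillings of positive braid closures}
Near each $o\in P$ choose coordinates $(x,y)\in S^1\times[-1,\infty)$, with $y\to\infty$ at $o$, and let $(p_x,p_y)$ be the dual coordinates. Fix $n\geq1$. For each $o$, let $b_o:S^1\to(0,\infty)$ be an $n$-valued smooth function whose graph has only transverse double points, at distinct values of $x$. The \emph{positive braid closure} $\La$ is the Legendrian lift of these graphs, co-oriented towards the marked points. It \emph{contains a half twist} if, for some $o$ and some interval of values of $x$, every two strands cross exactly once over that interval.

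An \emph{exact filling} of $\La$ is a properly embedded Lagrangian $L\subset T^*\Sop$ with $\lambda|_L=df$ such that, outside a compact set, $L$ is the cone over $\La$ and $f=0$. A smooth path of fillings that is constant outside a compact set is induced by a compactly supported Hamiltonian isotopy. No component of $L$ is closed. Indeed, $\Sop$ carries a function without critical points, so compact subsets of $T^*\Sop$ are displaceable, and a displaceable closed Lagrangian is not exact \cite{Gro}.

To compare fillings with weaves we make their ends graphical, as in \cite[Section 2.3]{CL}. Let $h(r)$ vanish for $r\leq1$ and equal $r\log r-r$ for $r\geq2$. Let $\rho(y)$ vanish near $y=-1$ and equal $1$ for $y\geq0$. The time-one flow of $\rho(y)h(p_y)$ sends the point $(x,b_o(x),-rb_o'(x),r)$ of the cone to $(x,b_o(x)+\log r,-rb_o'(x),r)$ when $r\geq2$. It therefore identifies exact fillings with the exact Lagrangians whose non-compact part is
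\begin{equation}\label{eq:end}
\text{the graph of } df,\qquad f=e^{y-b_o(x)},\quad y\gg0 .
\end{equation}
We use this graphical model everywhere except in Section \ref{sec:sheaves}. For $\Sop=\R^2$ and $y=2\log|q|$, the end \eqref{eq:end} is a radial cone in $\R^4$ over a satellite of the standard unknot. So we recover the usual fillings in the $4$-ball, and the braid $\beta\Delta^2$ gives the rainbow closure of $\beta$ \cite[Section 2.1]{CL}.

An orientation of $L$ is \emph{coherent} if $\pi$ preserves orientation on the ends \eqref{eq:end}. The ends are transverse to the fibers. Hence the Maslov index $\mu(\gamma)\in\Z$ of $TL$ relative to the fibers is defined both for loops $\gamma$ in $L$ and for arcs with endpoints on the ends. A coherent orientation exists exactly when all these indices are even. We call $L$ \emph{graded} if they all vanish.

\subsection{Weaves and their moves}\label{ssec:weaves}
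The \emph{front} of $L$ is the image of $(\pi,f):L\to\Sop\times\R$. Since $L$ is embedded, two sheets of the front over the same point have different slopes. So they always cross transversely.

Suppose that at some point the tangent plane of $L$ equals that of the fiber. In cotangent coordinates $(q,p)$ around it, $L=\{q=\nabla g(p)\}$ with $\Hess g(p_0)=0$. We call the point \emph{simple} if the cubic term of $g$ at $p_0$ has three distinct real linear factors. This term is then $\re\zeta^3$ in a suitable linear coordinate $\zeta$. After subtracting the affine part of $g$ and rescaling, $g$ converges smoothly to its cubic term. Thus $\pi|_L$ is a double branched cover near the point. The front has a \emph{trivalent vertex} there, from which three crossing arcs leave in distinct directions.

\begin{definition}
A filling $L$ is (the Lagrangian projection of) a \emph{free weave} if it is transverse to the fibers except at finitely many simple points, and its front is generic in the following sense. No further sheet passes through a trivalent vertex. At most three sheets meet at any point, and three sheets meet transversely. Singular points of the front at different heights lie over the same point of $\Sop$ only when exactly two crossing arcs cross transversely in the projection.
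\end{definition}

The loci where the $i$-th and $(i+1)$-st heights agree form the $n$-graph of the weave, and triple points are its hexavalent vertices. This is the notion of \cite{CZ}. Indeed, cutting off the terms of $g$ of order at least four, at a small scale, changes $\Hess g$ by $O(|p-p_0|^2)$. It is therefore an isotopy through free weaves, after which each trivalent vertex is the exact $D_4^-$ model $(\zeta^2,\re\zeta^3)$ up to affine changes. A weave is a branched cover of $\Sop$, so it has a coherent orientation.

The \emph{moves} are the following non-degenerate bifurcations of fronts.
\begin{itemize}
\item[(M1)] Two triple points are created or cancelled, as a sheet becomes tangent to the crossing arc of two others.
\item[(M2)] A sheet passes through a trivalent vertex.
\item[(M3)] Four sheets pass through one point.
\item[(M4)] Singularities at different heights pass over each other in the projection: two arcs become tangent, three arcs become concurrent, or a trivalent or hexavalent vertex crosses an arc.
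\end{itemize}
These are the bifurcations behind the equivalences of \cite[Theorem 4.2]{CZ}. For instance, (M1) gives the candy twist and the flop, and (M2) is the push-through.

\section{Hamiltonian isotopies from Lagrangian fibrations}\label{sec:fibration}

In this section $S$ is a compact connected oriented surface with non-empty boundary, and $N$ is an open collar neighborhood of $\dd S$.

\subsection{Anti-invariant structures}
Fix an orientation-preserving immersion $z=q_1+iq_2:S\to\C$ and write $\lambda=\re(w\,dz)$, with $w=p_1-ip_2$. Then $X=T^*S=S\times\C$ has a flat K\"ahler structure $(J_0,\eta_0)$, and $\omega=\re(dw\wedge dz)$. Put $\omega_0'=\im(dw\wedge dz)$. We scale the norm on $2$-forms so that $\omega,\omega_0',\eta_0$ is an orthonormal basis of the self-dual forms.

Let $\omega'$ be a $2$-form, not necessarily closed, with $\omega\wedge\omega'=0$ and $\omega'\wedge\omega'=\omega\wedge\omega$. There is a unique almost complex structure $J$ for which $\Omega=\omega+i\omega'$ has type $(2,0)$, and we call such a $J$ \emph{anti-invariant}. A real $2$-plane is $J$-complex if and only if $\Omega$ vanishes on it. In particular, $J$-holomorphic curves are Lagrangian. The possible forms are
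\[
\omega'=\frac{\cos\varphi\;\omega_0'+\sin\varphi\;\eta_0+v}{\sqrt{1-|v|^2}},\qquad \varphi\in\R,\quad v\text{ anti-self-dual},\quad |v|<1 .
\]
We write $J(\varphi,v)$ for the corresponding structure, so that $J(0,0)=J_0$.

For an oriented plane $\ell$, let $v(\ell)$ be the value of $v$ on a positive orthonormal basis. Then $|v(\ell)|\leq|v|$. If $\ell$ is Lagrangian, its \emph{phase} $\theta$ is defined by $\eta_0(\ell)+i\omega_0'(\ell)=e^{-i\theta}$. Then $\omega'(\ell)$ is a positive multiple of $\sin(\varphi-\theta)+v(\ell)$. Hence $\ell$ is $J(\varphi,v)$-complex as soon as
\begin{equation}\label{eq:phase}
\varphi=\theta-\arcsin v(\ell).
\end{equation}
The tangent plane $\ell_0$ of a fiber, with its $J_0$-orientation, has phase $0$. A graph $\{p=Mq\}$, oriented by $\pi$, has $\theta=-\arg\det(1+iM)\in(-\pi,\pi)$. The phase computes the Maslov index. So a filling is graded if and only if it has a coherent orientation whose phase lifts to a real function with values in $(-\pi,\pi)$ on the ends.

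The forms $\omega'$ that vanish on $\ell_0$ are
\[
\omega'_{a,c}=\sum_{j=1}^2\big(a_{1j}\,dp_j\wedge dq_2-a_{2j}\,dp_j\wedge dq_1\big)+c\,dq_1\wedge dq_2,
\]
with $a$ symmetric and $\det a=1$. We call the structure \emph{vertical} if $a$ is positive definite. It is convenient to allow any positive definite $a$, rescaling $(a,c)$ afterwards. The form $\omega'_{a,c}$ vanishes on the Lagrangian planes $\{p=Mq\}$ and $\{q=Ap\}$ exactly when
\begin{equation}\label{eq:MA}
\tr(aM)+c=0\qquad\text{and}\qquad \tr(\adj(a)A)+c\det A=0,
\end{equation}
respectively, where $\adj$ is the adjugate matrix. Both conditions are linear in $(a,c)$.

The vertical structures at a point form a connected set containing $J_0$. So each is $J(\varphi,v)$ with $\varphi=-\arcsin v(\ell_0)$, and we always use this value of $\varphi$. The triples $(a,c,M)$ that solve the first equation in \eqref{eq:MA} also form a connected set, containing $(1,0,0)$. Hence a complex graph in a vertical structure satisfies \eqref{eq:phase} with its phase in $(-\pi,\pi)$.

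\subsection{Foliations by holomorphic planes}
A smooth family $J_\tau=J(\varphi_\tau,v_\tau)$, $\tau=(s,t)\in[0,1]^2$, is \emph{admissible} if $(\varphi_\tau,v_\tau)=0$ for $t=0$ and outside a fixed compact subset of $X$, and if the fibers over $N$ are $J_\tau$-holomorphic for all $\tau$.

\begin{prop}\label{prop:straight}
For an admissible family there is a smooth family of Hamiltonian diffeomorphisms $\psi_{s,t}$ of $X$ such that $\psi_{s,t}$ maps every fiber onto a $J_{s,t}$-holomorphic plane. For each $s$, the path $\psi_{s,t}$ starts at the identity and is generated by Hamiltonians that vanish over $N$. If for some $s$ all fibers are $J_{s,t}$-holomorphic for all $t$, then $\psi_{s,t}=\mathrm{id}$ for that $s$.
\end{prop}

Extend $J_\tau$ by $J_0$ to $Y=S\times\PP$. Choose Hermitian metrics on $(Y,J_\tau)$ that depend smoothly on $\tau$, with fundamental forms $\eta_\tau$. We choose them, and a number $R$, so that on $\{|w|\geq R\}$ we have $J_\tau=J_0$ and the metric is a fixed product K\"ahler metric. Put $K=\{|w|\leq R\}$.

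A \emph{line} is an embedded $J_\tau$-holomorphic sphere homologous to $\{q\}\times\PP$. We use the following standard facts, none of which needs a taming form: positivity of intersections, the adjunction formula \cite{MS}, automatic transversality \cite{Gro,HLS}, and Gromov compactness for spheres of bounded area \cite{Gro,Hum}. They have these consequences.
\begin{itemize}
\item[-] Distinct lines are disjoint. The fibers over $N$ are lines, so all other lines lie over the compact set $S\setminus N$.
\item[-] A line meets each section $S\times\{w\}$, $R<|w|\leq\infty$, once and transversely.
\item[-] Each line is a leaf of a local foliation by lines, which persists and varies smoothly with $\tau$.
\end{itemize}
Call $\tau$ \emph{good} if for every $q\in S$ there is a line $C_q$ through $(q,\infty)$. The union of the $C_q$ is then open and compact. So they are the fibers of a smooth fibration $\pi_\tau:Y\to S$.

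\begin{lemma}\label{lem:area}
The area $A(q)=\int_{C_q}\eta_\tau$ is bounded uniformly over all good $\tau$ and all $q\in S$.
\end{lemma}

\begin{proof}
We write $c$ for positive constants independent of $\tau$ and $q$. We first control how the ends of the lines move with $q$, and then use this to differentiate the area.

\emph{Step 1: The ends.} This step is a simple form of the higher integrability of holomorphic motions; compare \cite{Ast}. Put $\zeta=1/w$. Over $|\zeta|<1/R$, the line $C_q$ is the graph of a holomorphic map $\zeta\mapsto\sigma(q,\zeta)\in S$ with $\sigma(q,0)=q$. For each $\zeta$, the map $\sigma(\cdot,\zeta)$ is a diffeomorphism of $S$. Let $Z=z\circ\sigma$ and $D_j=\dd Z/\dd q_j$. These functions are holomorphic in $\zeta$, with $D_1=1$ and $D_2=i$ at $\zeta=0$.

Since $\sigma(\cdot,\zeta)$ is a diffeomorphism, $D_1$ has no zeros and $D_2/D_1$ takes values in the upper half-plane. By the Schwarz lemma, $D_2/D_1$ stays in a fixed compact subset of that half-plane for $|\zeta|\leq r:=1/(2R)$. So $|D_1|^2$ is at most $c$ times the Jacobian of $\sigma(\cdot,\zeta)$, and
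\begin{equation}\label{eq:L2}
\int_S|D_1(q,\zeta)|^2\,dq\leq c\qquad\text{for }|\zeta|\leq r .
\end{equation}
The function $k=\log|D_1|$ is harmonic in $\zeta$ and vanishes at $0$. Write $\langle\cdot\rangle$ for the mean over $|\zeta|=r$, so that $\langle k\rangle=0$ and $\langle|k|\rangle=2\langle k^+\rangle$. For $|\zeta|\leq r/9$ the Poisson kernel differs from $1$ by at most $1/4$. Hence $k(\zeta)\leq\frac12\langle k^+\rangle$, and Jensen's inequality gives
\[
|D_1(q,\zeta)|^4\leq\langle e^{2k^+}\rangle\leq1+\langle|D_1|^2\rangle\qquad\text{for }|\zeta|\leq r/9 .
\]
Together with \eqref{eq:L2}, this shows that
\begin{equation}\label{eq:L4}
G(q):=\sup_{|\zeta|\leq r/9}\big(|D_1|+|D_2|\big)\qquad\text{satisfies}\qquad\int_SG^4\,dq\leq c .
\end{equation}

\emph{Step 2: The variation of a line.} Fix $q$ and a unit vector $\xi\in T_qS$. Let $\nu$ be the normal field along $C=C_q$ that describes its variation in the direction $\xi$. The set $D=C\cap\{|w|\leq18R\}$ is a closed disk in $X$. The form $\Omega$ vanishes on every line, so Cartan's formula gives
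\[
d(\iota_\nu\Omega)+\iota_\nu d\Omega=0\qquad\text{on }D.
\]
Let $j$ be the complex structure of $C$ and $\alpha=\iota_\nu\omega|_C$. The form $\iota_\nu\Omega|_C$ has type $(1,0)$, so it equals $\alpha-i\,\alpha\circ j$. Since $d\Omega=i\,d\omega'$, we get $\alpha=du$ for a function $u$ on $D$, and $d(du\circ j)=\iota_\nu d\omega'|_C$.

Because $C$ is Lagrangian, $|\nu|\leq c|\nabla u|$ on $C\cap K$. Moreover $d\omega'$ is supported in $K$. Thus, for the induced metric,
\begin{equation}\label{eq:jacobi}
|\Delta u|\leq c\,|\nabla u|\ \text{ on }C\cap K,\qquad \Delta u=0\ \text{ on }D\setminus K .
\end{equation}
Near $\dd D$ we have $du=-\re(\dd_\xi Z\,dw)$, so $|du|\leq G(q)\,|dw|$ along $\dd D$. Normalize $u$ to vanish at a point of $\dd D$. Then $|u|\leq cG$ on $\dd D$. By \eqref{eq:jacobi}, $u$ solves an equation $\Delta u=\langle b,\nabla u\rangle$ with $b$ bounded. The maximum principle \cite[Chapter 3]{GT} now gives $|u|\leq cG$ on all of $D$, however large the area of $D$ may be.

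\emph{Step 3: The variation of area.} Put $E=\int_D|\nabla u|^2$ and $I=\int_{C\cap K}|\nabla u|$, so that $I\leq(AE)^{1/2}$. Integrating by parts and using \eqref{eq:jacobi},
\[
E\leq\Big|\int_{\dd D}u\,du\circ j\Big|+\int_D|u|\,|\Delta u|\leq cG^2+cG\,(AE)^{1/2}.
\]
Hence $E\leq cG^2(1+A)$ and $I\leq cG(1+A)$. The form $d\eta_\tau$ is supported in $K$, and therefore
\[
|\dd_\xi A|=\Big|\int_C\iota_\nu d\eta_\tau\Big|\leq cI\leq cG\,(1+A).
\]
By \eqref{eq:L4}, the gradient of $\log(1+A)$ is bounded in $L^4(S)$. Morrey's inequality then bounds the oscillation of $\log(1+A)$ on $S$. Over $N$ the lines are fibers, whose areas are bounded. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:straight}]
The good parameters form an open set which contains $\{t=0\}$. To see that this set is closed, let $\tau_k\to\tau$ with $\tau_k$ good, and fix $q\notin N$. By Lemma \ref{lem:area}, a subsequence of the lines through $(q,\infty)$ converges to a connected union of $J_\tau$-spheres.

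Since $\pi_2(S)=0$, each sphere represents a multiple $d_i$ of the fiber class, where $d_i\geq0$ is its intersection number with $S\times\{\infty\}$. We have $\sum d_i=1$. The sphere with $d_i=1$ is simple, and so it is a line by adjunction. Every other non-constant sphere is null-homologous. By positivity of intersections it is disjoint from this line, which contradicts connectedness. So the limit is a line through $(q,\infty)$. Thus every $\tau$ is good.

Fix $s$ and write $\pi_t=\pi_{s,t}|_X$. The fibers of $\pi_t$ are Lagrangian planes. Choose vector fields $\nu_t$ with $d\pi_t(\nu_t)=-\dd_t\pi_t$. As in Step 2, the restriction of $\iota_{\nu_t}\omega$ to each fiber of $\pi_t$ is closed, and it does not depend on this choice. So there is a unique function $H_t$ that vanishes on $\{w=2R\}$ and satisfies $dH_t=-\iota_{\nu_t}\omega$ on each fiber. It is smooth in $(s,t)$ and vanishes over $N$. Its Hamiltonian vector field differs from $\nu_t$ by a field tangent to the fibers of $\pi_t$.

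The flow of $H_t$ is complete. Indeed, for $|w|\geq2R$ we have $H_t=\re\int_{2R}^w\dd_tZ\,dw$ along each fiber. As $\pi_t$ extends smoothly to $Y$, the $z$-derivatives of $H_t$ are $O(|w|)$, and so $|\dot w|=O(|w|)$. The flow $\psi_{s,t}$ satisfies $\pi_t\circ\psi_{s,t}=\pi$, as required. If $\pi_t=\pi$ for all $t$, then $H_t=0$.
\end{proof}

\section{Graded fillings as Legendrian weaves}\label{sec:graded}

Let $L_s$, $s\in[0,1]$, be a smooth path of fillings that is constant outside a compact set. Choose $y_0$ so that all $L_s$ are given by \eqref{eq:end} over $\{y\geq y_0-1\}$. We apply Section \ref{sec:fibration} to $S=\Sop\setminus\{y>y_0\}$ and $N=\{y_0-\frac12<y\leq y_0\}$. We write $\bL=\{(x,s):x\in L_s\}\subset X\times[0,1]$.

\subsection{Making a filling holomorphic}

\begin{lemma}\label{lem:vertical}
Suppose that over an open set $U\subset S$ a filling $L$ is transverse to the fibers except at simple points. Then $L$ is holomorphic over $U$ for a vertical structure that equals $J_0$ for large $|w|$. In particular, free weaves are graded.
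\end{lemma}

\begin{proof}
The conditions \eqref{eq:MA} are linear and the condition $a>0$ is convex. So it suffices to find $(a,c)$ locally and use a partition of unity. Away from $L$ take $(1,0)$. Near a transverse point take $a=1$ and $c=-\tr M$.

Near a simple point, write $\Hess g(p)=\sum_i(p-p_0)_iM_i(p)$ with $M_1,M_2$ smooth and symmetric. At $p_0$ these two matrices span the plane of Hessians of the cubic term. That plane is the orthogonal complement of a positive definite matrix. So near $p_0$ there is a smooth positive definite $b(p)$ with $\tr(bM_i)=0$ for $i=1,2$. Take $\adj(a)=b$ and $c=0$.

For a weave we may take $U=S$. Then $\varphi+\arcsin v(TL)$ is a continuous real lift of the phase. It lies in $(-\pi,\pi)$ on the ends, so $L$ is graded.
\end{proof}

\begin{lemma}\label{lem:family}
If the $L_s$ are graded, there is an admissible family such that $L_s$ is $J_{s,1}$-holomorphic for every $s$. If the path is constant near $s=0,1$ and $L_0,L_1$ are free weaves, we can also arrange that all fibers are $J_{s,t}$-holomorphic for $s$ near $0,1$ and all $t$.
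\end{lemma}

\begin{proof}
Let $\theta:\bL\to\R$ be the lift of the phase that lies in $(-\pi,\pi)$ on the ends. We construct $(\varphi,v)$ on $X\times[0,1]$. Over a neighborhood of $\overline N$, take the vertical structure given by Lemma \ref{lem:vertical}. For large $|w|$, take $(0,0)$. In the second case, for $s$ near $0$ and $1$, take the vertical structures of Lemma \ref{lem:vertical} for $L_0$ and $L_1$. By convexity these choices can be made to agree.

Wherever $(\varphi,v)$ has been defined, equation \eqref{eq:phase} holds along $\bL$ with $\ell=TL_s$. For $s$ near $0,1$ this uses that every component of $L_s$ has an end, so that the lift $\theta$ is unique. After shrinking the neighborhoods slightly, extend $v$ to $X\times[0,1]$ with $|v|<1$. Then define $\varphi$ on $\bL$ by \eqref{eq:phase}, and extend it by a partition of unity. Finally put
\[
v_t=tv,\qquad \varphi_t=t\big(\varphi+\arcsin v(\ell_0)\big)-\arcsin\big(tv(\ell_0)\big).
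\]
This path runs from $(0,0)$ to $(\varphi,v)$. Wherever $(\varphi,v)$ is vertical, \eqref{eq:phase} holds for $\ell_0$ for every $t$.
\end{proof}

\subsection{General position}

\begin{prop}\label{prop:generic}
Suppose that there is a smooth family of anti-invariant structures $J_s$ for which both $L_s$ and all the fibers are holomorphic. Then $L_s$ can be $C^\infty$-approximated by a path of fillings that are free weaves except for finitely many moves \textup{(M1)--(M4)}. If the path is a constant free weave near $s=0$ and near $s=1$, it can be left unchanged near these values.
\end{prop}

\begin{proof}
\emph{Step 1: The tangency points.} Let $\cT\subset\bL$ be the compact set where $L_s$ is not transverse to the fiber. At such a point the two tangent planes are complex lines, so they coincide. Thus near $\cT$ we have $L_s=\{q=\nabla g_s(p)\}$ locally, with $\Hess g_s=0$ on $\cT$. By \eqref{eq:MA},
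\begin{equation}\label{eq:linear}
\tr(b\,\Hess g_s)=0,\qquad\text{where }\ b=\adj(a)+\tfrac c2\adj(\Hess g_s).
\end{equation}
Since $\det a=1$, the matrix $b$ is definite on a neighborhood $U$ of $\cT$ in $\bL$. We regard $b$ as a fixed function on $U$, and \eqref{eq:linear} as a linear elliptic equation in the variable $p$. For any solution, the Hessian is either zero or non-degenerate.

At a point of $\cT$, the function $g_s$ is not affine to infinite order. Otherwise strong unique continuation \cite{Aro} would put a whole component of $L_s$ inside a fiber, whereas every component has an end. The first non-affine term of the Taylor series of $g_s$ solves \eqref{eq:linear} with frozen coefficients. So in suitable linear coordinates it is $\re\zeta^d$ with $d\geq3$. In particular the tangency points of each $L_s$ are isolated, and such a point is simple exactly when $d=3$.

\emph{Step 2: Making them simple.} Let $W\to U$ be the rank two bundle of symmetric matrices $A$ with $\tr(bA)=0$. Fix $(x_0,s_0)\in\cT$ and a small disk around $x_0$ in the coordinate $p$, whose closure contains no other tangency point of $L_{s_0}$. Solve the Dirichlet problem for \eqref{eq:linear} on this disk, with boundary values given by two quadratic polynomials whose Hessians span $W$ at $(x_0,s_0)$. The solutions depend smoothly on $s$. If the disk is small, Schauder estimates on the rescaled disk \cite[Chapter 6]{GT} show that their Hessians still span $W$ at $(x_0,s_0)$.

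Cut these solutions off near the boundary of the disk. Then multiply them by a function of $s$ supported so close to $s_0$ that $\cT$ avoids the annulus where the first cut-off varies. The resulting functions are supported in $U$ and solve \eqref{eq:linear} near $\cT$. By compactness we obtain finitely many such functions $k_1,\dots,k_m$ whose Hessians span $W$ along $\cT$. In the relative case we only do this away from $s=0,1$, since near those values the points are already simple.

Replace $g_s$ by $g_s+\sum\epsilon_ik_i$. That is, keep $p$ fixed and add $\sum\epsilon_i\nabla k_i$ to $q$. For small $\epsilon$ this is a path of fillings. Its tangency points lie near $\cT$, where \eqref{eq:linear} still holds, and they are the zeros of the section $\Hess(g_s+\sum\epsilon_ik_i)$ of $W$. By Sard's theorem this section is transverse to zero for almost every small $\epsilon$. At a zero with $d>3$ its derivative in $p$ would vanish. The single remaining direction $\dd_s$ cannot span $W$, so there is no such zero. Hence all tangency points are simple, and they form finitely many disjoint arcs parametrized by $s$.

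\emph{Step 3: Making the fronts generic.} Two kinds of small perturbation preserve this structure. We may add to $f$ any function supported in the transverse locus. We may also add to $g_s$ a function that is affine near one of the arcs, which translates that vertex in position and height.

Along the arcs, generic perturbations achieve the following. Two vertices never lie over the same point, as this has codimension two. At finitely many times, one at a time, a vertex meets another sheet or passes over a crossing arc of two other sheets, with non-zero speed. At these times the sheet or arc is transverse to the three edges at the vertex. These events are (M2) and a case of (M4), and nothing else happens near the vertices.

Away from the vertices, the jets of different sheets can be perturbed independently, so the multijet transversality theorem applies. Consider the coincidences among the heights of the sheets over a point $(q,s)$ of the $3$-manifold $S\times[0,1]$.
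\begin{itemize}
\item[-] A single coincidence is transverse for each fixed $s$, because $L_s$ is embedded.
\item[-] Two coincidences, which give a triple point or two double points, occur along curves. Generically $s$ is a Morse function on these curves. Its critical points are (M1) and the tangencies in (M4).
\item[-] Three coincidences occur at isolated points. A quadruple point is (M3). A triple point with a double point, or three double points, are the remaining cases of (M4).
\item[-] Four coincidences do not occur.
\end{itemize}
By compactness there are finitely many events. At all other times the filling is a free weave.
\end{proof}

\subsection{From graded fillings to weaves}

\begin{thm}\label{thm:graded}
Every graded filling is compactly supported Hamiltonian isotopic to a free weave.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:family} and Proposition \ref{prop:straight} to the constant path $L_s=L$. The surfaces $\psi_{s,t}^{-1}(L)$ are fillings with the same ends and the same primitive there, because the Hamiltonians vanish over $N$. Both $L'_s=\psi_{s,1}^{-1}(L)$ and the fibers are holomorphic for the anti-invariant structure $\psi_{s,1}^*J_{s,1}$. By Proposition \ref{prop:generic}, some $L'_s$ is joined to a free weave by a path of fillings.
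\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
A path of fillings is induced by a Hamiltonian isotopy, which gives one implication. Conversely, let $L_s$ be a compactly supported Hamiltonian isotopy between two free weaves, constant near $s=0,1$. All $L_s$ are graded by Lemma \ref{lem:vertical}. Apply the second part of Lemma \ref{lem:family}, and then Proposition \ref{prop:straight}. We have $\psi_{s,1}=\mathrm{id}$ for $s$ near $0,1$, so $\psi_{s,1}^{-1}(L_s)$ is a path of fillings with the same endpoints. It satisfies the hypothesis of Proposition \ref{prop:generic}, which gives the required path.
\end{proof}

\section{Sheaf quantization and the Maslov class}\label{sec:sheaves}

In view of Theorem \ref{thm:graded}, it remains to prove the following.

\begin{prop}\label{prop:maslov}
If $L$ has a coherent orientation, or if $\La$ contains a half twist, then $L$ is graded.
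\end{prop}

In this section fillings are conical at infinity and are viewed in $T^*\Sigma$. We work with unbounded complexes over $\Bbbk=\Z/2$.

\subsection{Sheaves on positive braid closures}
We use the following theorem, which makes no assumption on the Maslov class.

\begin{thm}[Jin--Treumann \cite{JT}]\label{thm:JT}
Let $L\subset T^*\Sigma$ be an embedded exact Lagrangian that is conical at infinity over $\La$. Then $L$ carries a locally constant sheaf of categories $\Brane_L$, whose stalk is the category of complexes of $\Bbbk$-modules, and there is a fully faithful functor
\[
Q:\Gamma(L,\Brane_L)\longrightarrow\Sh_\La(\Sigma).
\]
\end{thm}

We recall what we need from the construction. The category $\Brane_L$ is that of microlocal sheaves on the Legendrian lift of $L$. Parallel transport in it is the shift by the Maslov index, up to an overall sign convention \cite[Section 7.5]{KS}. The sheaf $Q(\cP)$ is the direct image of a sheaf on $\Sigma\times\R$ that has microstalks $\cP$ along this lift and vanishes at one end of $\R$. So $Q(\cP)$ vanishes near any point whose fiber misses $L$, and in particular near $P$. Its microstalks along $\La$ are the stalks of $\cP$ on the ends of $L$.

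Let $\cF\in\Sh_\La(\Sigma)$ vanish near $P$. For now we allow the number of strands to depend on the marked point. By \cite[Section 3]{STZ}, $\cF$ is locally constant off the front, and its stalk at a point of the front is that of the adjacent region with largest $y$. Descend from a marked point with $n$ strands along a line $x=\mathrm{const}$ that avoids the crossings. We see maps
\[
0=F_0(x)\longrightarrow F_1(x)\longrightarrow\cdots\longrightarrow F_n(x)=V,
\]
where $V$ is the stalk in the connected region that lies beyond all the strands. The cones $E_i(x)$ of these maps are the microstalks. At each crossing, the four adjacent stalks form a cocartesian square. We call $\cF$ \emph{strict} if all these maps are injective on cohomology.

Triangulate $\Sigma$ so that the front is a subcomplex. Then $\cF$ is a complex of representations of the poset of simplices. For two representations, the groups $\Ext^k(\cA,\cB)$ are computed by the complex with terms
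\begin{equation}\label{eq:bar}
\bigoplus_{\sigma_0<\dots<\sigma_k}\Hom(\cA_{\sigma_0},\cB_{\sigma_k}).
\end{equation}
In particular they vanish for $k\geq3$. It follows that the truncation triangle $\tau^{\leq j}\cF\to\cF\to\tau^{>j}\cF$ splits whenever
\begin{equation}\label{eq:ext}
\Ext^2(\cH^{j+1}\cF,\cH^j\cF)=0 .
\end{equation}

\begin{lemma}\label{lem:half}
Suppose that the $n$ strands at some marked point form a half twist over $[x_0,x_1]$.
\begin{enumerate}
\item For each $i$, the map $F_i(x_0)\oplus F_{n-i}(x_1)\to V$ is a quasi-isomorphism.
\item If $\cF$ is strict and its stalks have finite-dimensional cohomology in each degree, then \eqref{eq:ext} holds for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Any two reduced words for the half twist are related by Legendrian isotopies supported over $(x_0,x_1)$. By \cite{GKS}, these transport $\cF$ without changing the maps in question. So we may assume that the first $i$ strands, and the last $n-i$ strands, are first reversed among themselves, and that the two blocks then cross in a grid. Pasting the cocartesian squares of the grid gives a cocartesian square with corners $0$, $F_i(x_0)$, $F_{n-i}(x_1)$ and $V$.

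(2) Put $\cA=\cH^{j+1}\cF$ and $\cB=\cH^j\cF$. By strictness, all their generization maps are injective. By \eqref{eq:bar} and the trace pairing, a linear functional on $\Ext^2(\cA,\cB)$ is a collection of maps $g_{vec}:\cB_c\to\cA_v$, indexed by flags consisting of a vertex $v$, an edge $e$ and a triangle $c$, that annihilates the coboundaries. There are three kinds of coboundary.
\begin{itemize}
\item[-] Those indexed by $v<c$ say that $g_{vec}$ does not depend on $e$.
\item[-] Those indexed by $e<c$ say that the composite $g_c:\cB_c\to\cA_v\subset\cA_c$ does not depend on $v$.
\item[-] Those indexed by $v<e$ say that $g_c$ and $g_{c'}$ agree on $\cB_e$ when $c$ and $c'$ share the edge $e$.
\end{itemize}
Thus all the $g_c$ are restrictions of one locally constant map $g:H^jV\to H^{j+1}V$. Moreover $g_c$ takes values in $\cA_v$ for each vertex $v$ of $c$. Applying this to the triangles just below the $i$-th strand gives
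\[
g\big(H^jF_i(x)\big)\subset H^{j+1}F_{i-1}(x)\qquad\text{for all $i$ and $x$}.
\]
By (1), $H^jV$ is the direct sum of the subspaces $H^jF_i(x_0)\cap H^jF_{n+1-i}(x_1)$. The map $g$ sends the $i$-th of them into $H^{j+1}F_{i-1}(x_0)\cap H^{j+1}F_{n-i}(x_1)$, which is zero by (1). So $g=0$.
\end{proof}

\subsection{Vanishing of the Maslov class}

\begin{proof}[Proof of Proposition \ref{prop:maslov}]
Let $L'$ be a component of $L$, with $n_o(L')$ strands at the marked point $o$. Write $\mu(\pi_1L')=m\Z$ with $m\geq0$, and put
\[
E=\bigoplus_{j\in m\Z}\Bbbk[j].
\]
The surface $L'$ retracts onto a graph, and $E$ is invariant under all the monodromy shifts. So there is an object $\cP\in\Gamma(L',\Brane_{L'})$ with stalk $E$. It is indecomposable, because the set of degrees in the stalk of a direct summand is invariant under $m\Z$.

By Theorem \ref{thm:JT} for $L'$, the sheaf $\cF=Q(\cP)$ is indecomposable as well. Its microstalks are shifts of $E$, and any two of them differ by the Maslov index of an arc joining the corresponding ends. We claim that $\cF$ is strict and satisfies \eqref{eq:ext} for all $j$.

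Suppose first that $L$ has a coherent orientation. Then all Maslov indices are even, so the cohomology of all the microstalks lies in degrees of a single parity. The long exact sequences show that $\cF$ is strict and that its cohomology sheaves lie in that parity. This gives \eqref{eq:ext}.

Suppose next that there is a half twist at $o$. The strands of $L'$ also form a half twist there. By Lemma \ref{lem:half}(1), each map $F_i(x_0)\to V$ is injective on cohomology. So $H^*V$ is a direct sum of $n_o(L')$ shifts of $E$. At any marked point $o'$ and any $x$, the long exact sequences give
\begin{equation}\label{eq:count}
\dim H^jV\leq\sum_i\dim H^jE_i(x),
\end{equation}
and equality holds for all $j$ exactly when the maps at $x$ are injective on cohomology. Both sides are $m$-periodic in $j$. Summing over a period, or over all $j$ if $m=0$, we get $n_o(L')\leq n_{o'}(L')$. This holds for every component $L'$, and the sum of either side over the components is $n$. So equality holds, both here and in \eqref{eq:count}. Thus $\cF$ is strict, and Lemma \ref{lem:half}(2) gives \eqref{eq:ext}.

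In both cases all the truncation triangles of $\cF$ split. Being indecomposable, $\cF$ is concentrated in one degree. By strictness, all its microstalks are concentrated in that same degree. Therefore $m=0$, and every arc between two ends of $L'$ has Maslov index zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
A free weave has a coherent orientation, and compactly supported isotopies preserve this property. Conversely, a coherently oriented filling is graded by Proposition \ref{prop:maslov}, so it is isotopic to a free weave by Theorem \ref{thm:graded}. Part (2) follows from Proposition \ref{prop:maslov}, since graded fillings have coherent orientations.
\end{proof}

\section{Conjugate fillings and related applications}\label{sec:appl}

We take $L(\bG)$ to be conical at infinity, with primitive vanishing there, by cutting off its ends as in \cite[Section 2.1]{CL}. Orient it as $\Sigma$ over the white regions and in the opposite way over the black ones. Then every oriented strand of $\La(\bG)$ has its co-orientation on its right. A Hamiltonian isotopy that moves the boundary means one that is homogeneous at infinity and supported over a compact subset of $\Sop$.

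\begin{proof}[Proof of Corollary \ref{cor:plabic}]
A Hamiltonian isotopy from $L(\bG)$ to a weave induces a Legendrian isotopy of the boundary, and it pulls back the coherent orientation of the weave. Conversely, a Legendrian isotopy from $\La(\bG)$ to a positive braid closure extends to a Hamiltonian isotopy, and Theorem \ref{thm:exist}(1) applies to the image of $L(\bG)$.

If $\La(\bG)$ is a knot, one of the two orientations of $L(\bG)$ is coherent. If the closure contains a half twist, use Theorem \ref{thm:exist}(2). An isotopy through immersed fronts keeps the co-orientation on the right of every strand, so the resulting orientation is coherent.
\end{proof}

\begin{ex}\label{ex:bigon}
Let $\bG\subset\R^2$ be a cycle with one black and one white vertex. After a Reidemeister II move, $\La(\bG)$ consists of the inward and outward conormal lifts of two concentric circles. Under the identification $T^{*,\infty}\R^2\cong J^1S^1$ these are the $1$-jets of two distinct constants. So $\La(\bG)$ is Legendrian isotopic to the closure of the trivial $2$-braid.

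However, $L(\bG)$ is an annulus whose two oriented boundary components have rotation numbers $+1$ and $-1$. Its boundary is therefore null-homologous in $T^{*,\infty}\R^2$, whereas the boundary of a weave is not. Thus $L(\bG)$ is not isotopic to a weave in $T^*\R^2$. The orientation condition cannot be dropped from Theorem \ref{thm:exist} or from Corollary \ref{cor:plabic}.
\end{ex}

The hypotheses of the next result are modeled on Goncharov's ideal webs \cite{Gon}.

\begin{prop}\label{prop:webs}
Suppose that $\chi(\Sop)<0$ and that each oriented strand of $\bG$ is freely homotopic to a small circle that has a marked point on its right. Suppose also that in the universal cover the strands are embedded, and that no two of them pass through two common points in the same order. Then $L(\bG)$ is Hamiltonian isotopic to a free weave.
\end{prop}

\begin{proof}
By \cite{dGS}, any system of curves can be made minimally crossing by isotopies, triangle moves, and removals of monogons and bigons. Triangle moves and bigon removals preserve the two conditions in the universal cover. Hence no monogon ever occurs, and the two sides of each removed bigon are oppositely co-oriented. So all the moves are Legendrian isotopies through immersed fronts.

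The result is a family of disjoint circles around the marked points, co-oriented towards them. Their sum is null-homologous in $\Sop$, because it bounds $\pi(L(\bG))$. So each marked point has the same number of circles, and Corollary \ref{cor:plabic} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
By Theorem \ref{thm:exist}, each class contains a free weave with two sheets. Let $h\geq0$ be the distance between the sheets, and let $\Gamma=h^{-1}(0)$ be the graph of the weave. The function $h$ is proper, it is a multiple of $e^y$ near each marked point, and it has no critical points off $\Gamma$. Hence each component of $\Sigma\setminus\Gamma$ is a disk with one marked point. So $\Gamma$ is dual to an ideal triangulation, possibly with self-folded triangles. Every move involves at least three sheets. By Theorem \ref{thm:unique}, the isotopy class of $\Gamma$ therefore depends only on the Hamiltonian isotopy class of the filling. By \cite[Theorem 1.1]{CL}, every ideal triangulation arises in this way from its conjugate Lagrangian.

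It remains to show that two free weaves with isotopic graphs are Hamiltonian isotopic. We may assume that their vertices have the exact $D_4^-$ form, so that the mean of the two sheets is a smooth function on $\Sop$. After an isotopy of the base, the two graphs coincide and the distance functions $h_0,h_1$ agree near the vertices. Along the edges, both are absolute values of defining functions. So a further isotopy makes $h_0=h_1$ near $\Gamma$. Translating the fibers by an exact form then makes the two means agree.

On each annulus of $\Sop\setminus\Gamma$, the maps $h_0,h_1$ are circle bundles over $(0,\infty)$ that agree near both ends. So $h_1=h_0\circ\phi$ for a compactly supported diffeomorphism $\phi$ of the annulus. Composing $\phi$ with Dehn twists that preserve $h_0$, we may assume that there is a compactly supported isotopy $\phi_t$ from the identity to $\phi$. The functions $h_0\circ\phi_t$ have no critical points off $\Gamma$, so they define a path of free weaves joining the two given ones.
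\end{proof}

\end{document}
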